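\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newtheorem{tm}{Theorem}
\newtheorem{pp}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{cl}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{req}{Remark}
\newcommand{\K}{\mathbf K}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\ord}{ord}

\title[Optimal order at simple and multiple roots]{Optimal order of approximation of simple and multiple roots of analytic systems: a proof of the Kung--Traub conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Deflation restores quadratic convergence at a multiple root by using more derivatives. We ask how much convergence a given number of evaluations can give, whatever the method.

In one variable we prove that an iteration without memory that uses $n$ evaluations has order at most $2^{n-1}$. This is the conjecture made by Kung and Traub in 1974. The bound holds for arbitrary adaptively chosen linear functionals and at roots of each multiplicity. It is attained by an iteration that does not know the multiplicity. In $N$ variables we prove a bound given by the recurrence $R(n)=R(n-1)+R(n-N)$, and deduce that the best efficiency is asymptotic to $(\log N)/N$. Finally, in two variables, quadratic convergence at roots of corank one and multiplicity $\mu$ needs exactly $\log_2\mu+O(1)$ evaluations. With fewer than $\log_2\mu$, no iteration is even contracting at all such roots. The lower bounds come from a Darboux transformation with respect to the position of the root.

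\medskip\noindent\textsc{R\'esum\'e.}
Nous d\'emontrons la conjecture de Kung et Traub pour toute information lin\'eaire et toute multiplicit\'e, et nous l'\'etendons aux syst\`emes. En deux variables, la convergence quadratique vers une racine de corang un et de multiplicit\'e $\mu$ co\^ute $\log_2\mu+O(1)$ \'evaluations.
\end{abstract}

\maketitle
\tableofcontents

\noindent\textbf{Index of notation.}
$\K$, $\E$, $\mu$, $v$, $\varphi$, $\ord$: Section~\ref{s1}.\quad
$R_N(n)$: Section~\ref{s2}.\quad
$\|g\|$, $\Pi_D$, family, size, complexity, strategy: Section~\ref{s4}.\quad
Frame: Section~\ref{s5}.\quad
$\gamma_s$, $e_{k,i}$, $|\psi|_k$: Section~\ref{s9}.

\section{Evaluations, order and multiplicity}\label{s1}

Let $\K$ be $\R$ or $\C$. We denote by $\E$ the space of entire functions on $\C^N$ with Taylor coefficients in $\K$, with the topology of uniform convergence on compact sets. A \emph{system} is an element $F=(F_1,\dots,F_N)$ of $\E^N$. The \emph{multiplicity} $\mu$ of a root $\zeta\in\K^N$ is the dimension of the local algebra $\C\{x-\zeta\}/(F_1,\dots,F_N)$.

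\begin{defin}
A root $\zeta$ is \emph{ordinary of valuation $v\ge1$} if every $F_c$ vanishes to order at least $v$ at $\zeta$, and the homogeneous parts of degree $v$ of the $F_c$ at $\zeta$ have no common zero in $\C^N\setminus\{0\}$. A root has \emph{corank one} if $DF(\zeta)$ has rank $N-1$.
\end{defin}

An ordinary root has multiplicity $v^N$, and $v=1$ gives the regular roots. When $N=1$, every root of a nonzero function is ordinary and $v=\mu$.

\begin{defin}
An \emph{evaluation} of $F$ is a vector $(L_1(F_1),\dots,L_N(F_N))$, where the $L_c$ are continuous $\K$-linear forms on $\E$.
\end{defin}

Thus the value at a point of $\K^N$ of $F$, or of one of its partial derivatives of any order, is one evaluation. So is a divided difference or an integral over a compact set. A Jacobian matrix takes $N$ evaluations.

\begin{defin}
An \emph{iteration with $n$ evaluations} is a rule $\varphi$ that starts from a point $x\in\K^N$ and makes $n$ successive evaluations of $F$. The linear forms used in each of them may depend on $x$ and on the earlier answers. The rule returns a point $\varphi(F,x)\in\K^N$ that depends only on $x$ and on the $n$ answers.
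\end{defin}

These are the iterations \emph{without memory}. The dependences are arbitrary: we assume no rationality, continuity or measurability. A rule that is only partially defined is extended in any way.

\begin{defin}
The \emph{order} of $\varphi$ at a root $\zeta$ of $F$ is
\[
\ord(\varphi;F,\zeta)=\liminf_{x\to\zeta}\frac{\log|\varphi(F,x)-\zeta|}{\log|x-\zeta|},
\]
where $|\cdot|$ is the Euclidean norm.
\end{defin}

If $|\varphi(F,x)-\zeta|=O(|x-\zeta|^p)$, the order is at least $p$. Hence an upper bound on $\ord$ also bounds the order in the usual sense. Our counterexamples are entire, so the bounds apply to methods designed for analytic or smooth functions.

\section{Content of this study}\label{s2}

Giusti and Yakoubsohn \cite{GY} construct a Newton operator that converges quadratically to an isolated multiple root. The more singular the root, the more derivatives their operator uses. Two questions follow. What is the highest order that $n$ evaluations can give? Is the extra cost at a singular root unavoidable?

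The first question is old even for a simple root in one variable. Kung and Traub \cite{KT} reached order $2^{n-1}$ with $n$ evaluations of $f$ and its derivatives, and conjectured that no iteration without memory does better. Since then a multipoint method has been called ``optimal'' when it meets this bound, at simple roots and at multiple ones; see \cite{PNPD}.

Define integers $R_N(n)$ by
\begin{equation}\label{rec}
R_N(n)=1\quad(1\le n\le N),\qquad R_N(n)=R_N(n-1)+R_N(n-N)\quad(n>N).
\end{equation}
Then $R_1(n)=2^{n-1}$, and $R_2(n)$ is the $n$-th Fibonacci number. We prove three results.

\begin{itemize}
\item[1--] \emph{The order barrier} (Theorem~\ref{T1}). For every $v$ and every iteration with $n$ evaluations, some system has an ordinary root of valuation $v$ at which
\[
\ord(\varphi;F,\zeta)\le R_N(n).
\]
The case $N=v=1$ contains the Kung--Traub conjecture (Corollary~\ref{C1}). For systems, Newton's method has the optimal order for its cost, and the frozen-Jacobian methods are asymptotically the most efficient ones as $N\to\infty$ (Corollary~\ref{C2}).
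\item[2--] \emph{In one variable, multiplicity costs nothing} (Theorem~\ref{T2}). A single iteration with $n$ evaluations has order at least $2^{n-1}$ at every root of every nonzero function.
\item[3--] \emph{In two variables it does} (Theorem~\ref{T3}). The least number of evaluations giving quadratic convergence at all roots of corank one and multiplicity $\mu$ lies between $\log_2\mu$ and $\log_2\mu+8$. The lower bound holds for every $N\ge2$, and already for linear convergence. So in several variables no iteration of fixed cost contracts towards every isolated root.
\end{itemize}

The idea of the lower bounds is the following. An adversary must be able to move the root without changing the answers already given. For this it needs perturbations that are killed by the linear forms already used and that have a prescribed leading term at the root. At a particular position $b$ of the root, such perturbations may not exist. We therefore keep whole families $H(b)$ of them, depending rationally on $b$. When a new form $\ell$ is chosen, we put $\lambda(b)=\ell(H(b))$ and replace $H$ by
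\begin{equation}\label{darboux}
\frac{\partial H}{\partial b}-\frac{\lambda'}{\lambda}\,H .
\end{equation}
The new family is killed by $\ell$ and by all the earlier forms, and its order of vanishing at $b$ is lower by one. If $b$ is still free in a disc of radius $r$, then $\lambda'/\lambda=O(1/r)$ on a comparable disc, \emph{whatever $\ell$ is}. This factor $1/r$ is the whole price of an evaluation. In one variable it can at most square the uncertainty on the root.

Sections~\ref{s4} to~\ref{s6} prepare the tools. The three theorems are stated and proved in Sections~\ref{s7}, \ref{s8} and~\ref{s9}. Section~\ref{s10} works out an example.

\section{Connection with earlier work}\label{s3}

The theory of maximal order goes back to Traub \cite{Tr}. Brent, Winograd and Wolfe \cite{BWW} proved that iterations with memory which evaluate $f,\dots,f^{(d)}$ at each point have order at most $d+2$. Perturbing the function while keeping the past answers is already the principle of their proof.

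Wo\'zniakowski \cite{Wo} proved the Kung--Traub conjecture for $n\le3$, and for Hermite information, in which a derivative is evaluated only together with all the lower ones. Wasilkowski \cite{Wa} extended this to a wider class, which includes the cases where the associated Birkhoff interpolation problem is well poised. To our knowledge the general case has remained open. The remaining information cannot be dismissed as wasteful. Jarratt \cite{Ja} obtains order $4$ from $f(x)$, $f'(x)$, $f'(z)$ by placing $z$ close to a position where the interpolation problem is singular, and Kacewicz \cite{Ka} gains order from an integral of $f$.

For regular roots of systems, the frozen-Jacobian methods are due to Traub \cite{Tr} and Shamanskii \cite{Sh}. Their efficiency was studied by Brent \cite{Br}. We know of no earlier matching bound for general linear information.

In one variable, Schr\"oder \cite{Sch} restored quadratic convergence at a multiple root with a number of evaluations independent of $\mu$. In several variables Newton's method can diverge near an isolated root \cite{GO}. Remedies include deflation \cite{Le,LVZ,GY}, the reduction to one variable in corank one \cite{GLSY}, and recently a superlinear endgame in corank one \cite{KKZ}. These works give algorithms, whereas Theorem~\ref{T3}(1) is a lower bound for all algorithms.

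Several of our tools are borrowed. Formula \eqref{darboux} is the classical transformation of Darboux and Crum \cite{Cr}. What is new is to apply it in the position of the root, against adaptively chosen functionals. Section~\ref{s6} adapts Trojan's passage from the worst-case setting to the asymptotic one \cite[Chapter 10]{TWW}. The two algorithms that show sharpness combine the inverse interpolation of \cite{KT}, Schr\"oder's step, and the Schur complement used in \cite{GLSY,GY}.

\section{The functional setting}\label{s4}

For a power series $g=\sum g_\beta t^\beta$ in $t\in\C^N$ we put $\|g\|=\sum|g_\beta|$. For a system we take the maximum over the components. We write $\Pi_D$ for the polynomials of degree at most $D$ over $\K$. When $\K=\R$, linear forms and subspaces are complexified where necessary.

A \emph{ball} $B(a,r)$ is a closed ball of some $\C^m$ whose centre $a$ lies in $\K^m$.

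\begin{defin}
A \emph{family} on a ball $B$ is a holomorphic map $b\mapsto H(b)$ from $B$ to the polynomials of degree at most $D$ in $t$, of the form $A(t,b)/q(b)$, where $A$ and $q$ are polynomials over $\K$. Its \emph{size} is $\sup_B\|H(b)\|$. Its \emph{complexity} is the larger of the degrees of $A$ and $q$ in $b$. It \emph{lies in} a subspace $V$ if $H(b)\in V$ for all $b$.
\end{defin}

If $H$ lies in $V$, so do its derivatives with respect to $b$.

\begin{defin}
A \emph{strategy} with $n$ steps examines an unknown $g\in\Pi_D^N$. At step $k$ it chooses linear forms $\ell_{k,1},\dots,\ell_{k,N}$ on $\Pi_D$ as a function of the earlier answers, and it receives the numbers $\ell_{k,c}(g_c)$. Elements of $\Pi_D^N$ that produce the same $n$ answers are \emph{indistinguishable}.
\end{defin}

The letter $C$ denotes constants $\ge1$, which may change from line to line. They may depend on dimensions, degrees, complexities and data that have been fixed. They never depend on the linear forms, or on the quantities called $h$, $r$ and $M$.

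\section{Linear forms and the Darboux transformation}\label{s5}

\begin{lm}\label{pivot}
Let $H_1,\dots,H_p$ be families on $B=B(a,r)$, of size at most $M$ and complexity at most $d$, lying in $V$. Let $\ell$ be a linear form. There are an index $*$, a ball $B'\subset B$ of radius $r/C$, and rational functions $\alpha_i$, $\alpha_{il}$ over $\K$, with the following properties.
\begin{itemize}
\item[1--] On $B'$ we have $|\alpha_i|\le C$ and $|\alpha_{il}|\le C/r$.
\item[2--] The families $H_i-\alpha_iH_*$ and $\partial H_i/\partial b_l-\alpha_{il}H_*$ lie in $V\cap\ker\ell$. On $B'$ their sizes are at most $CM$ and $CM/r$ respectively, and their complexities are at most $C$.
\end{itemize}
The constant $C$ depends only on $p$, $d$ and the number of parameters.
\end{lm}

\begin{proof}
Write $\lambda_i(b)=\ell(H_i(b))=p_i(b)/q(b)$, with a common denominator and bounded degrees. If all the $p_i$ are zero, take $B'=B(a,r/2)$ and all the $\alpha$'s equal to zero. Otherwise choose $*$ so that $\sup_B|p_*|$ is maximal.

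There is a ball $B'\subset B(a,r/2)$ of radius $r/C$ on which
\[
|p_*|\ge\frac1C\sup_B|p_*|,\qquad |q|\ge\frac1C\sup_B|q|.
\]
To see this, rescale so that $B$ is the unit ball and both suprema equal $1$. Such pairs of polynomials of bounded degree form a compact set, and a nonzero polynomial does not vanish at all real points of $B(0,1/4)$. So $|p_*q|\ge1/C$ at one of these points. The gradients of $p_*$ and $q$ are bounded, and the claim follows.

Put
\[
\alpha_i=\frac{\lambda_i}{\lambda_*}=\frac{p_i}{p_*},\qquad
\alpha_{il}=\frac{\partial_l\lambda_i}{\lambda_*}=\frac{\partial_lp_i}{p_*}-\frac{p_i}{p_*}\,\frac{\partial_lq}{q}.
\]
By construction $\ell$ kills the families of assertion 2. All the bounds follow from Cauchy's inequality on $B(a,r/2)$.
\end{proof}

Now let the parameter $b$ range over $\C^N$, the space of the variable $t$.

\begin{defin}
A \emph{frame of order $j$} is a collection of families $H_\beta$, indexed by the multi-indices with $|\beta|=j$, such that
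\[
H_\beta(b)(t)=(t-b)^\beta+O(|t-b|^{j+1})\qquad\text{as }t\to b .
\]
\end{defin}

The next lemma says that $N$ linear forms cost only one factor $1/r$.

\begin{lm}\label{frame}
Suppose that $V$ contains a frame of order $j+1$ on $B(a,r)$, of size at most $M$ and complexity at most $d$. Let $V'$ be the subspace of $V$ on which $N$ given linear forms vanish. Then $V'$ contains a frame of order $j$ on a ball of radius $r/C$ inside $B(a,r)$, of size at most $CM/r$ and complexity at most $C$.
\end{lm}

\begin{proof}
Start from the list of the families of the frame. For each of the first $N-1$ forms in turn, apply Lemma~\ref{pivot} and replace the list by the $H_i-\alpha_iH_*$ with $i\ne*$. On a ball of radius $r/C$ we obtain families $H_i$ of size at most $CM$, with
\[
H_i(b)(t)=Q_{i,b}(t-b)+O(|t-b|^{j+2}),
\]
where the $Q_{i,b}$ are homogeneous of degree $j+1$. The matrix of their coefficients is bounded by $C$. It has full rank and its least singular value is at least $1$, because each step multiplies it by a matrix containing an identity block. So the $Q_{i,b}$ span a subspace $T_b$ of codimension $N-1$ in the forms of degree $j+1$.

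Apply Lemma~\ref{pivot} to the last linear form, and keep this time the families
\[
X_{il}=\partial H_i/\partial b_l-\alpha_{il}H_* .
\]
They lie in $V'$, have size at most $CM/r$, and satisfy
\[
X_{il}(b)(t)=-(\partial_lQ_{i,b})(t-b)+O(|t-b|^{j+1}),
\]
where $\partial_l$ now differentiates the form $Q_{i,b}$ in its $l$-th variable.

The $\partial_lQ_{i,b}$ span all forms of degree $j$. Otherwise they would all be killed by a nonzero homogeneous differential operator $A(\partial)$ of order $j$ with constant coefficients. The $N$ independent operators $\partial_lA(\partial)$ would then kill $T_b$, whose codimension is only $N-1$.

The coefficient matrices of the $Q_{i,b}$ stay in a fixed compact set. Hence, at the centre of the current ball, some maximal minor of the $\partial_lQ_{i,b}$ has modulus at least $1/C$. By Cauchy's inequality this persists, with another $C$, on a ball of radius $r/C$. Inverting the corresponding submatrix gives the frame, as bounded combinations of the $X_{il}$.
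\end{proof}

\section{From a worst case to a fixed system}\label{s6}

An adversary produces a bad system for each starting point, but the order is defined for one fixed system. The next lemma passes from the first to the second without any regularity of $\varphi$. The multiplier $w$ hides each new perturbation from all the evaluations made before.

\begin{lm}\label{cond}
Let $\varphi$ be an iteration, $D$ an integer, and $\Omega_1,\Omega_2,\dots$ open subsets of $(\K^N)^3$. Let $\mathcal C$ be a locally closed subset of $\E^N\times\K^N$. Suppose that for every $(F,\zeta)\in\mathcal C$, every polynomial $w$ over $\K$ with $w(\zeta)\ne0$, every $\nu$ and every $\varepsilon>0$, there are
\begin{itemize}
\item[--] a starting point $x$,
\item[--] an infinite set $Z$ of points within distance $\varepsilon$ of $\zeta$,
\item[--] for each $z\in Z$, a system $G_z\in\Pi_D^N$ with $\|G_z\|\le\varepsilon$ and $(F+wG_z,z)\in\mathcal C$,
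\end{itemize}
such that all the systems $F+wG_z$ give the same answers to $\varphi$ started at $x$, and their common output $x^+$ satisfies $(x,x^+,z)\in\Omega_\nu$ for all $z\in Z$.

Then a dense set of pairs $(F,\zeta)\in\mathcal C$ has the following property: for each $\nu$ there is $x_\nu$ with $(x_\nu,\varphi(F,x_\nu),\zeta)\in\Omega_\nu$.
\end{lm}

\begin{proof}
Fix a complete metric on $\E^N\times\K^N$. Take $(F^0,\zeta^0)\in\mathcal C$ and an arbitrarily small closed neighbourhood $U_0$ of it such that $U_0\cap\mathcal C$ is closed. Put $\Lambda_0=\emptyset$ and $w_0=1$.

We construct pairs $(F^\nu,\zeta^\nu)\in\mathcal C$ with closed neighbourhoods $U_\nu$, finite sets $\Lambda_\nu$ of linear forms on $\E$, and polynomials $w_\nu$, such that
\begin{equation}\label{hide}
w_\nu(\zeta^\nu)\neq0,\qquad L(w_\nu g)=0\quad\text{for all }L\in\Lambda_\nu,\ g\in\Pi_D .
\end{equation}
Apply the hypothesis to $(F^{\nu-1},\zeta^{\nu-1})$, $w_{\nu-1}$ and $\nu$, with $\varepsilon$ so small that all the new pairs are interior to $U_{\nu-1}$. This gives $x_\nu$, $x_\nu^+$ and $Z$. Let $\Lambda_\nu$ be $\Lambda_{\nu-1}$ together with the forms used in this run of $\varphi$.

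The linear forms $w\mapsto L(wg)$ on polynomials, for $L\in\Lambda_\nu$ and $g\in\Pi_D$, span a space of finite dimension. The forms $w\mapsto w(z)$, $z\in Z$, are linearly independent. So for some $\zeta^\nu\in Z$ the form $w\mapsto w(\zeta^\nu)$ is outside that space, and there is a $w_\nu$ satisfying \eqref{hide}. Put $F^\nu=F^{\nu-1}+w_{\nu-1}G_{\zeta^\nu}$. Choose $U_\nu\subset U_{\nu-1}$ of diameter at most $1/\nu$, and so small that $(x_\nu,x_\nu^+,\zeta)\in\Omega_\nu$ whenever $(F,\zeta)\in U_\nu$.

The pairs converge to some $(F,\zeta)\in\mathcal C$ that belongs to every $U_\nu$. By \eqref{hide} and continuity, the forms in $\Lambda_\nu$ vanish on the components of $F-F^\nu$. Hence $\varphi(F,x_\nu)=\varphi(F^\nu,x_\nu)=x_\nu^+$.
\end{proof}

\section{The order barrier}\label{s7}

\begin{tm}\label{T1}
Let $N,v,n\ge1$, and let $\varphi$ be an iteration with $n$ evaluations in $N$ variables. There is a system $F\in\E^N$ with an ordinary root $\zeta$ of valuation $v$ such that
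\[
\ord(\varphi;F,\zeta)\le R_N(n).
\]
Such pairs $(F,\zeta)$ are dense among the pairs formed by a system and an ordinary root of valuation $v$.
\end{tm}

The proof needs a lemma that moves the root and a proposition that describes the adversary.

\begin{lm}\label{move}
Let $a,b\in B(0,1/4)\cap\K^N$ with $|a-b|\le r$, and let $M\ge1$ with $rM\le1$. Let $f$ be a series over $\K$ with $\|f\|\le A$ that vanishes to order at least $v$ at $a$. Suppose that for each $|\beta|<v$ the subspace $V\subset\Pi_D$ contains a polynomial
\[
H_\beta=(t-b)^\beta+O(|t-b|^{|\beta|+1}),\qquad\|H_\beta\|\le M .
\]
Then there is $g\in V$ with $\|g\|\le C_1rM$ such that $f+g$ vanishes to order at least $v$ at $b$. The constant $C_1$ depends only on $A$, $N$, $v$.
\end{lm}

\begin{proof}
Let $f_\beta$ and $H_{\alpha,\beta}$ be the Taylor coefficients of $f$ and $H_\alpha$ at $b$, for $|\alpha|,|\beta|<v$. We have $|f_\beta|\le Cr^{v-|\beta|}$ and $|H_{\alpha,\beta}|\le CM\le C/r$. Take $g=\sum c_\beta H_\beta$ with
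\[
c_\beta=-f_\beta-\sum_{|\alpha|<|\beta|}c_\alpha H_{\alpha,\beta}.
\]
By induction on $|\beta|$ we get $|c_\beta|\le Cr^{v-|\beta|}$, which is at most $Cr$.
\end{proof}

\begin{pp}\label{P1}
Let $P$ be a system of series over $\K$ with $\|P\|<\infty$ and an ordinary root of valuation $v$ at $0$. Let $D=n+v-1$ and $\eta>0$. There is a constant $C$ such that the following holds for every $0<h\le1/C$ and every strategy with $n$ steps.

There are a ball $B\subset B(0,h)$ of radius at least $h^{R_N(n)}/C$ and pairwise indistinguishable $g^b\in\Pi_D^N$, $b\in B\cap\K^N$, such that $\|g^b\|\le\eta$ and $b$ is an ordinary root of valuation $v$ of $P+g^b$.
\end{pp}

\begin{proof}
Having no common nonzero zero is an open condition on $N$ forms of degree $v$. So, for $\eta\le1$ and $h$ small enough, it suffices to make $P+g^b$ vanish to order at least $v$ at $b$. Let $C_1$ be given by Lemma~\ref{move} with $A=\|P\|+1$, and put
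\[
\theta=\min\Big(1,\frac{\eta}{(n+1)C_1}\Big).
\]
For $k=0,\dots,n$ we construct nested balls $B_k=B(a_k,r_k)$, numbers $M_k\ge1$ with $r_kM_k\le\theta$, and $g^k\in\Pi_D^N$. Let $V_{k,c}$ be the common kernel of the forms $\ell_{1,c},\dots,\ell_{k,c}$ that the strategy chooses when it examines $g^k$. We require:
\begin{itemize}
\item[(a)] $\|g^k\|\le k\eta/(n+1)$, and $P+g^k$ vanishes to order at least $v$ at $a_k$;
\item[(b)] each $V_{k,c}$ contains frames of all orders $0,\dots,D-k$ on $B_k$, of size at most $M_k$ and bounded complexity.
\end{itemize}
For $k=0$ take $B_0=B(0,h)$, $g^0=0$, the frames $(t-b)^\beta$, and $M_0=2^D$. We assume $h\le1/4$ and $hM_0\le\theta$. Negative indices will refer to stage $0$.

Suppose the stages before $k$ are done. The first $k-1$ answers for $g^{k-1}$ determine the forms $\ell_{k,c}$, and so the spaces $V_{k,c}$. The space $V_{k,c}$ is cut out of $V_{k-N,c}$ by at most $N$ forms. For $j\le D-k$, stage $k-N$ provides a frame of order $j+1$ in $V_{k-N,c}$, which we restrict to $B_{k-1}$. Apply Lemma~\ref{frame} for each $c$ and $j$ in turn, shrinking the ball each time. For a suitable constant $C_0$ we obtain the frames of (b) on a ball $B(a_k,r_{k-1}/C_0)\subset B_{k-1}$, with size at most
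\begin{equation}\label{Mk}
M_k=C_0\,M_{k-N}/r_{k-1}.
\end{equation}
Put $r_k=\theta/M_k$. This is at most $r_{k-1}/C_0$, so (b) holds on $B_k$.

Next we move the root from $a_{k-1}$ to $a_k$. Apply Lemma~\ref{move} to each component of $P+g^{k-1}$, with $r=r_{k-1}$ and the frames of stage $k-1$ taken at $b=a_k$. This gives $g^k$ with
\[
g^k_c-g^{k-1}_c\in V_{k-1,c},\qquad\|g^k-g^{k-1}\|\le C_1\theta\le\eta/(n+1).
\]
The first $k-1$ answers are unchanged. Hence the strategy chooses the same first $k$ evaluations for $g^k$ as for $g^{k-1}$, and stage $k$ is complete.

Finally take $B=B_n$. For $b\in B\cap\K^N$, Lemma~\ref{move} applies with the frames of stage $n$, since $D-n=v-1$. It gives $g^b$ with $g^b_c-g^n_c\in V_{n,c}$ and $\|g^b\|\le\eta$. All the $g^b$ are indistinguishable from $g^n$.

It remains to compute the radius. We have $r_0=h$ and $r_k=\theta/M_k$ for $k\ge1$. So \eqref{Mk} gives
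\[
M_1=C_0M_0/h,\qquad M_k=(C_0/\theta)\,M_{k-1}M_{k-N}\quad(k\ge2),
\]
where $M_{k-N}=M_0$ for $k\le N$. By \eqref{rec}, $M_k$ is a constant multiple of $h^{-R_N(k)}$. Thus $r_n\ge h^{R_N(n)}/C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Put $R=R_N(n)$. Let $\mathcal C$ be the set of pairs $(F,\zeta)$ where $\zeta$ is an ordinary root of valuation $v$ of $F$. It is locally closed. We check the hypothesis of Lemma~\ref{cond} with $D=n+v-1$ and
\[
\Omega_\nu=\{(x,x^+,z):\ 0<|x-z|<1/\nu,\ \ |x^+-z|>|x-z|^{R+1/\nu}\}.
\]
Let $F,\zeta,w,\nu,\varepsilon$ be given. For a small $\rho>0$, the system $P(t)=(F/w)(\zeta+\rho t)$ satisfies the hypothesis of Proposition~\ref{P1}. To $g\in\Pi_D^N$ associate the system $G$ with $G(\zeta+\rho t)=g(t)$. Choose $\eta$ so that $\|g\|\le\eta$ implies $\|G\|\le\varepsilon$.

Start $\varphi$ at $x=\zeta+2\rho h\,(1,0,\dots,0)$. Since $F$ and $w$ are fixed, running $\varphi$ on $F+wG$ defines a strategy examining $g$. Take the ball $B$ and the $g^b$ of Proposition~\ref{P1}. The corresponding systems $F+wG$ give the same answers, hence the same output $x^+$. Since $F+wG=w\,(F/w+G)$, the system associated with $g^b$ has an ordinary root of valuation $v$ at $z=\zeta+\rho b$.

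All these roots satisfy $\rho h\le|x-z|\le3\rho h$. Infinitely many of them satisfy $|x^+-z|\ge\rho h^R/(2C)$. For $h$ small enough, these form a set $Z$ as required.

Lemma~\ref{cond} now gives a dense set of pairs $(F,\zeta)$ with points $x_\nu\to\zeta$ such that $|\varphi(F,x_\nu)-\zeta|>|x_\nu-\zeta|^{R+1/\nu}$. For these pairs the order is at most $R$.
\end{proof}

\begin{cl}[The Kung--Traub conjecture]\label{C1}
Consider an iteration without memory, for real or for complex analytic functions of one variable, that uses $n$ values of the function or of its derivatives. If it has order at least $p$ at every simple root, then $p\le2^{n-1}$. The same is true if the $n$ values are those of arbitrary continuous linear functionals. It is also true if the iteration is only required to have order at least $p$ at the roots of one prescribed multiplicity.
\end{cl}

\begin{proof}
This is Theorem~\ref{T1} with $N=1$.
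\end{proof}

Say that an iteration with $n$ evaluations has \emph{efficiency} $(\log p)/n$ if $p\ge1$ is the infimum of its orders over all regular roots of all systems. Let $e_N$ be the supremum of the efficiencies in $N$ variables.

\begin{cl}\label{C2}
\begin{itemize}
\item[1--] For $1\le m\le N$, the highest order that $N+m$ evaluations can guarantee at regular roots is $m+1$. With at most $N$ evaluations, no order above $1$ can be guaranteed.
\item[2--] We have $e_N\le(\log N)/(N-1)$ for $N\ge3$, and $e_N\sim(\log N)/N$ as $N\to\infty$.
\end{itemize}
\end{cl}

\begin{proof}
By \eqref{rec}, $R_N(N+m)=m+1$ for $1\le m\le N$. The method that makes $m$ steps $x_{i+1}=x_i-DF(x_0)^{-1}F(x_i)$ uses $N+m$ evaluations and has order at least $m+1$ at every regular root \cite{Tr,Sh}. This proves assertion 1. Taking $m=\lceil N/\log N\rceil$ gives $e_N\ge(1-o(1))(\log N)/N$.

Let $s>0$ solve $e^{(N-1)s}(e^s-1)=1$. By induction $R_N(n)\le e^{s(n-1)}$, so $e_N\le s$. Moreover $(N-1)s\le\log(1/s)$. For $N\ge3$ this forces $s\le(\log N)/(N-1)$.
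\end{proof}

\begin{req}
One may prefer to count a whole tensor $D^jF(z)$ as a single evaluation. The bound $2^{n-1}$ then holds in every dimension. Indeed, for $F=(f(x_1),x_2,\dots,x_N)$ such a tensor contains only one value of a derivative of $f$, and Corollary~\ref{C1} applies.
\end{req}

\section{An optimal iteration in one variable}\label{s8}

\begin{tm}\label{T2}
Let $N=1$ and $n\ge2$. The iteration of Table~\ref{tab1} uses $n$ evaluations. At every root $\zeta$ of every nonzero $f\in\E$ it satisfies
\[
|\varphi(f,x)-\zeta|=O\Big(\big(e\log(1/e)\big)^{2^{n-1}}\Big),\qquad e=|x-\zeta|\to0 .
\]
Consequently the optimal order is exactly $2^{n-1}$ for every multiplicity, whether or not the multiplicity is known.
\end{tm}

\begin{table}[ht]
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Optimal iteration.} Input: $x$. If an operation is undefined, return $x$.
\begin{itemize}
\item[1--] Evaluate $f(x)$ and $f'(x)$. Let $m$ be the integer nearest to\\ $\log|f(x)|\,/\log|f(x)/f'(x)|$.
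\item[2--] Put $d=mf(x)/f'(x)$, $\tau=|d|\log(1/|d|)$ and $z_2=x-d$.
\item[3--] For $k=2,\dots,n-1$:
\begin{itemize}
\item[a.] Put $\delta_k=\tau^{2^{k-1}}$ and $w_k=z_k+\delta_k$. Evaluate $f(w_k)$.
\item[b.] Let $y_k$ be the $m$-th root of $d^mf(w_k)/f(x)$ nearest to $\delta_k$.
\item[c.] Put $z_{k+1}=Q(0)$, where $\deg Q\le k$, $Q(d)=x$, $Q'(d)=1$, and $Q(y_j)=w_j$ for $2\le j\le k$.
\end{itemize}
\item[4--] Output: $z_n$.
\end{itemize}
\end{minipage}}
\medskip
\caption{The shifts $\delta_k$ serve to identify the branch of the $m$-th root.}\label{tab1}
\end{table}

\begin{proof}
Write $f(t)=(t-\zeta)^\mu u(t)$ with $u(\zeta)\ne0$. Then $f(x)/f'(x)=(x-\zeta)/\mu+O(e^2)$. So for $x$ close to $\zeta$ we have $m=\mu$ and $d=x-\zeta+O(e^2)$. Put
\[
g(t)=\frac{d}{x-\zeta}\,(t-\zeta)\Big(\frac{u(t)}{u(x)}\Big)^{1/\mu},
\]
with the branch that is close to $1$. Then
\[
g^\mu=d^\mu f/f(x),\qquad g(x)=d,\qquad g'(x)=1,\qquad g'(\zeta)\to1 .
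\]
The inverse function $\psi=g^{-1}$ is holomorphic and bounded on a fixed disc about $0$, uniformly in $x$, and $\psi(0)=\zeta$.

We show by induction that $z_k-\zeta=O(d^2\tau^{2^{k-1}-2})$. This is true for $k=2$. If it is true for $k$, then $z_k-\zeta=o(\delta_k)$, because $d=o(\tau)$. Hence $g(w_k)=\delta_k(1+o(1))$, and therefore $y_k=g(w_k)$. So $Q$ is the Hermite interpolant of $\psi$ at the nodes $d,d,y_2,\dots,y_k$. The interpolation error at $0$ is
\[
z_{k+1}-\zeta=O(d^2y_2\cdots y_k)=O(d^2\tau^{2^k-2}).\qedhere
\]
\end{proof}

The constants in this proof depend only on bounds for $u$ and $1/u$ on a fixed disc about $\zeta$.

\section{The cost of a root of corank one}\label{s9}

\begin{tm}\label{T3}
Let $\mu\ge2$.
\begin{itemize}
\item[1--] Let $N\ge2$ and $2^n<\mu$. For every iteration $\varphi$ with $n$ evaluations there is a system $F\in\E^N$ with a root $\zeta$ of corank one and multiplicity $\mu$ such that
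\[
\limsup_{x\to\zeta}\frac{|\varphi(F,x)-\zeta|}{|x-\zeta|}\ge1 .
\]
\item[2--] Let $N=2$. The iteration of Table~\ref{tab2} uses $\lfloor\log_2\mu\rfloor+8$ evaluations. It satisfies $|\varphi(F,x)-\zeta|=O(|x-\zeta|^2)$ at every root of corank one and multiplicity $\mu$.
\end{itemize}
\end{tm}

We write $(t,y)$ for the two variables. If $\partial_yF_1\ne0$ at a root, then $F_1=0$ is locally a graph over the $t$-axis, and the multiplicity is the order of vanishing of $F_2$ along this graph.

For assertion 1 the adversary will move this curve, and the Darboux transformation will be taken with respect to its coefficients. We first prove the following proposition.

\begin{pp}\label{P2}
Let $P=(P_1,P_2)$ be series over $\K$ with $\|P\|<\infty$, $\partial_yP_1(0)\ne0$ and
\[
P(t,0)\equiv(0,\kappa t^\mu)\pmod{t^{\mu+1}},\qquad\kappa\ne0 .
\]
Let $2^n<\mu$, $D=\mu+n2^n$, $\eta>0$ and $T\ge1$. The following holds for all small enough $h>0$ and every strategy with $n$ steps.

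There are a polynomial $\gamma(t)$ over $\K$ with $\|\gamma\|\le1/2$ and $|\gamma(0)|\le h$, and pairwise indistinguishable $g^b\in\Pi_D^2$, $b\in[-Th,Th]$, with $\|g^b\|\le\eta$. The point $(b,\gamma(b))$ is a root of multiplicity $\mu$ of $P+g^b$, and $\partial_y(P_1+g_1^b)\ne0$ there.
\end{pp}

\begin{proof}
We may take $\eta\le1$ so small that the last condition is automatic for small $h$. Consider the curves $y=\gamma_s(t)$, where
\[
\gamma_s(t)=\sum_{l=0}^{n-1}\big(s_l\,h^{2^l}+s'_l\,t^{2^l}\big).
\]
The parameter $s=(s_l,s'_l)_l$ will stay in $B(0,1/(4n))$, so that $\|\gamma_s\|\le1/2$ and $|\gamma_s(0)|\le h$. Put
\[
e_{k,i}=h^{\max(2^k-i,\,0)}\,t^i,\qquad\Big|\sum_i\psi_ie_{k,i}\Big|_k=\sum_i|\psi_i| .
\]
These weighted norms satisfy $|\psi\chi|_k\le|\psi|_k\|\chi\|$. Also $|h^{2^l}|_k\le1$ and $|t^{2^l}|_k\le1$ for $l\ge k$. The doubling comes from the identities
\begin{equation}\label{double}
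e_{k+1,i}=h^{2^k}e_{k,i}\quad(i\le2^k),\qquad e_{k+1,i}=t^{2^k}e_{k,i-2^k}\quad(i>2^k).
\end{equation}

\emph{The induction.} At stage $k$ we have a current value $s^k\in\K^{2n}$ of the parameter, and $g^k\in\Pi_D^2$. The coordinates of $s$ with $l<k$ are frozen, and the others range over a ball $B_k$ of radius $1/C$ centred at their current values. With $V_{k,c}$ as in the proof of Proposition~\ref{P1}, we require:
\begin{itemize}
\item[(a)] $\|g^k\|\le k\eta/(n+1)$, and $(P+g^k)(t,\gamma_{s^k}(t))\equiv(0,\kappa t^\mu)\pmod{t^{\mu+1}}$;
\item[(b)] for $0\le j\le n-k$ and $0\le i\le\mu$, the space $V_{k,c}$ contains a family $H_{c,j,i}$ on $B_k$, of size and complexity at most $C$, such that
\[
H_{c,j,i}(s)\equiv e_{k,i}(t)\,(y-\gamma_s(t))^j\pmod{(y-\gamma_s(t))^{j+1}} .
\]
\end{itemize}
At stage $0$ take $s^0=0$, $g^0=0$ and $H_{c,j,i}=e_{0,i}(y-\gamma_s)^j$.

Suppose stage $k<n$ is done, and let $\ell_{k+1,c}$ be the next forms. Shrink $B_k$ to a concentric ball of radius $\theta$, a small constant chosen below. For each $c$ and each $j\le n-k-1$ in turn, apply Lemma~\ref{pivot} to $\ell_{k+1,c}$ and the list $(H_{c,j+1,i})_i$. With the corresponding $\alpha$ and $H_*$, the new family of index $(c,j,i)$ is
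\[
\frac{-1}{j+1}\Big(\frac{\partial H_{c,j+1,i}}{\partial s_k}-\alpha H_*\Big)\quad(i\le2^k),\qquad
\frac{-1}{j+1}\Big(\frac{\partial H_{c,j+1,i-2^k}}{\partial s'_k}-\alpha H_*\Big)\quad(i>2^k).
\]
It lies in $V_{k+1,c}$. We have $\partial\gamma_s/\partial s_k=h^{2^k}$ and $\partial\gamma_s/\partial s'_k=t^{2^k}$, and $H_*$ is divisible by $(y-\gamma_s)^{j+1}$. So \eqref{double} gives the congruence of (b) at stage $k+1$. The centre of the last ball defines $s^{k+1}$, and we freeze $s_k$ and $s'_k$ at their new values.

We must restore (a) along the new curve. Let $f=P_c+g^k_c$. Since $\|\gamma_s\|\le1/2$,
\[
f(t,\gamma_{s^{k+1}})-f(t,\gamma_{s^k})=(\gamma_{s^{k+1}}-\gamma_{s^k})\,\chi,\qquad\|\chi\|\le\|f\| .
\]
Only coordinates with $l\ge k$ have moved. Hence the truncation $\psi=\sum_{i\le\mu}\psi_ie_{k,i}$ of this difference satisfies $|\psi|_k\le2n\theta\|f\|$. Using the families of stage $k$, put
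\[
g^{k+1}_c=g^k_c-\sum_{i\le\mu}\psi_i\,H_{c,0,i}(s^{k+1}).
\]
The correction lies in $V_{k,c}$, so it changes neither the first $k$ answers nor the forms $\ell_{k+1,c}$. It restores the congruence of (a). Its norm is at most $C\theta$, where $C$ comes from stage $k$ and does not depend on $\theta$. We choose $\theta$ so that $C\theta\le\eta/(n+1)$. This completes the induction.

\emph{The last move.} Put $\gamma=\gamma_{s^n}$ and $f_c(t)=(P_c+g^n_c)(t,\gamma(t))$. These series have bounded norm, and by (a) we have $f_1=O(t^{\mu+1})$ and $f_2=\kappa t^\mu+O(t^{\mu+1})$. For $|b|\le Th$, let $\psi^1$ be the Taylor polynomial of $f_1$ at $b$ of degree $\mu$, and $\psi^2$ that of $f_2$ of degree $\mu-1$. The coefficient of $t^i$ in either of them is $O(h^{\max(\mu-i,1)})$. Since $2^n\le\mu-1$, we have
\[
\max(\mu-i,1)\ge\max(2^n-i,0)+1,
\]
and so $|\psi^c|_n=O(h)$. Write $\psi^c=\sum_i\psi^c_ie_{n,i}$ and put
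\[
g^b_c=g^n_c-\sum_i\psi^c_i\,H_{c,0,i}(s^n).
\]
For small $h$ we have $\|g^b\|\le\eta$, and $g^b$ is indistinguishable from $g^n$. Along $y=\gamma(t)$, the system $P+g^b$ equals $(f_1-\psi^1,f_2-\psi^2)$, which is congruent to
\[
\big(0,\ (\kappa+O(h))(t-b)^\mu\big)\pmod{(t-b)^{\mu+1}} .
\]
So $(b,\gamma(b))$ is a root of multiplicity $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}, assertion 1]
It is enough to treat $N=2$. Indeed, apply an iteration in $N$ variables to systems $(F_1(t,y),F_2(t,y),x_3,\dots,x_N)$, start it at $(t,y,0,\dots,0)$, and project its output. This defines an iteration in two variables whose error is no larger.

Let $\mathcal C$ be the set of pairs $(F,\zeta)$ where $\zeta$ is a root of multiplicity $\mu$ and $\partial_yF_1(\zeta)\ne0$. It is locally closed, since the Taylor coefficients of $F_2$ along the curve $F_1=0$ vary continuously. We check the hypothesis of Lemma~\ref{cond}, with degree bound $\mu D$ and
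\[
\Omega_\nu=\{(x,x^+,z):\ 0<|x-z|<1/\nu,\ \ |x^+-z|>(1-1/\nu)|x-z|\}.
\]
Let $F,\zeta,w,\nu,\varepsilon$ be given. Write the curve $F_1=0$ near $\zeta$ as $t\mapsto\zeta+(t,\Gamma(t))$, and let $\Gamma_\mu$ be the Taylor polynomial of $\Gamma$ of degree $\mu$. For a small $\rho>0$ put
\[
\Theta(t,y)=\zeta+\big(\rho t,\ \rho y+\Gamma_\mu(\rho t)\big).
\]
Then $P=(F/w)\circ\Theta$ satisfies the hypothesis of Proposition~\ref{P2}. To $g\in\Pi_D^2$ associate $G=g\circ\Theta^{-1}$, of degree at most $\mu D$. Choose $\eta$ so that $\|g\|\le\eta$ implies $\|G\|\le\varepsilon$.

Running $\varphi$ on $F+wG$ from $x=\zeta$ defines a strategy. Proposition~\ref{P2} gives systems with a common output $x^+$ and with roots $z_b=\Theta(b,\gamma(b))$. For $Th/2\le b\le Th$ and $Th$ small,
\[
|z_{\pm b}-x|\ge\rho b,\qquad|z_b+z_{-b}-2x|\le C(h+b^2),
\]
where $C$ depends only on $\Theta$. Thus $z_b$ and $z_{-b}$ are almost symmetric about $x$, and
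\begin{align*}
|x^+-z_b|+|x^+-z_{-b}|&\ge|z_b-z_{-b}|\\
&\ge|z_b-x|+|z_{-b}-x|-|z_b+z_{-b}-2x|\\
&\ge\big(1-C(1/T+Th)\big)\big(|z_b-x|+|z_{-b}-x|\big).
\end{align*}
Choose $T$ large and then $h$ small. For each such $b$, at least one point $z\in\{z_b,z_{-b}\}$ satisfies $(x,x^+,z)\in\Omega_\nu$. These points form the required infinite set, and Lemma~\ref{cond} concludes the proof.
\end{proof}

\begin{table}[ht]
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Quadratic iteration in corank one.} Inputs: $x=(t,y)$ and $\mu$.
\begin{itemize}
\item[1--] Evaluate $F$ and $DF$ at $x$. Permute the equations and the variables so that $\partial_yF_1(x)$ is an entry of $DF(x)$ of largest modulus.
\item[2--] Apply Table~\ref{tab1} to $F_1(t,\cdot)$ from $y$, with $m=1$ and $k=\lfloor\log_2\mu\rfloor+4$ evaluations. Call the result $\tilde y$ and put $z=(t,\tilde y)$.
\item[3--] Evaluate $F$ and $DF$ at $z$. At that point put\\ $a=-\partial_tF_1/\partial_yF_1$ and $S=\partial_tF_2+a\,\partial_yF_2$.
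\item[4--] Output: $z$ if $|F_2(z)|^2\le|F_1(z)|$, and $z-\mu\,\dfrac{F_2(z)}{S}\,(1,a)$ otherwise.
\end{itemize}
\end{minipage}}
\medskip
\caption{}\label{tab2}
\end{table}

\begin{proof}[Proof of Theorem~\ref{T3}, assertion 2]
The first two evaluations of step 2 were already made in step 1. So the total is $3+(k-2)+3=\lfloor\log_2\mu\rfloor+8$.

Let $e=|x-\zeta|$ be small. The entry chosen in step 1 does not vanish at $\zeta$, so $F_1=0$ is a graph $y=\Gamma(t)$. The function $\psi(t)=F_2(t,\Gamma(t))$ has a root of multiplicity $\mu$ at $\zeta_1$. Put $\delta=t-\zeta_1$ and $\sigma=|F_1(z)|$, and note that $\sigma$ is comparable to $|\tilde y-\Gamma(t)|$. The estimate of Theorem~\ref{T2} is uniform in $t$, and $2^{k-1}>4\mu$. Hence $\sigma=O(e^{4\mu})$. Moreover
\[
F_2(z)=\psi(t)+O(\sigma),\qquad S=\psi'(t)+O(\sigma),\qquad a=\Gamma'(t)+O(\sigma).
\]
If $|F_2(z)|^2\le\sigma$, then $|\delta|^\mu=O(\sigma^{1/2})=O(e^{2\mu})$, and so $z-\zeta=O(e^2)$.

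Otherwise $\psi(t)=F_2(z)(1+o(1))$, so that $\sigma=O(|\delta|^{2\mu})$. Then $\mu F_2(z)/S=\delta+O(\delta^2)$, and the output is
\[
\big(t-\delta,\ \Gamma(t)-\Gamma'(t)\delta\big)+O(\delta^2)=\zeta+O(e^2).\qedhere
\]
\end{proof}

\section{Example}\label{s10}

We follow the adversary against Jarratt's information $f(0)$, $f'(0)$, $f'(z)$ at a simple root. The starting point is $x=0$, and the root $b$ is at distance of order $h$ from it. Start from $(t-b)^3$ and apply \eqref{darboux} three times, normalising the leading coefficient at $t=b$ each time. This gives
\[
H_1=\frac{t\,(t-b)^2}{b},\qquad H_2=\frac{t^2(t-b)}{b^2},\qquad H_3=\frac{t^2(2t-3z)}{b^2(2b-3z)} .
\]
The polynomial $H_3$ is killed by the three forms and takes the value $1$ at $b$.

The family $H_3$ has a pole when $z=2b/3$, which is the position that Jarratt's method aims at. If the root were exactly there, no cubic killed by the three forms could move it. But $z$ is chosen after only two evaluations, when $b$ is still free in an interval of length of order $h^2$. The adversary can therefore ensure that $|2b-3z|\ge h^2/C$. Then $\|H_3\|\le Ch^{-4}$, and the root remains free in an interval of length of order $h^4$. This agrees with the order $4$ of Jarratt's method.

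The first values of the barrier are:
\[
\begin{array}{c|cccccccc}
n&1&2&3&4&5&6&7&8\\\hline
R_1(n)&1&2&4&8&16&32&64&128\\
R_2(n)&1&1&2&3&5&8&13&21\\
R_3(n)&1&1&1&2&3&4&6&9
\end{array}
\]
The first row is attained for every multiplicity. For $N\ge2$ we have shown that $R_N(n)$ is attained at regular roots when $n\le2N$. We have not determined the exact optimal order for $N\ge2$ and $n>2N$, nor the exact cost of roots of corank at least two.

\end{document}
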